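\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{corm}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cthm}[lem]{Theorem}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\lra}[1]{\langle #1\rangle}
\newcommand{\jz}{\langle z\rangle}
\newcommand{\tJ}{\widetilde{J}}
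\newcommand{\tb}{\widetilde{b}}
\newcommand{\wh}[1]{\widehat{#1}}
\DeclareMathOperator{\arcsinh}{arcsinh}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Invertibility of the modified scattering map]{Invertibility of the modified scattering map for a scalar quasilinear wave equation satisfying the weak null condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equation $g^{\alpha\beta}(u)\partial_\alpha\partial_\beta u=0$ in three space dimensions, with small smooth data that decay like $|x|^{-\sigma}$. For every $0<\sigma<1$ we prove that the solution is global, that it has $C^\infty$ modified scattering data with the same rate of decay, and that the map from Cauchy data to scattering data is a diffeomorphism between neighborhoods of zero. Thus the modified wave operator exists and is complete on a single class of solutions. The theorem fails for $\sigma=0$ and for $\sigma\geq1$. The proof applies the Nash--Moser theorem to the equation written in optical coordinates.
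\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the scattering theory of the equation
\begin{equation}\label{qwe}
g^{\alpha\beta}(u)\partial_\alpha\partial_\beta u=0\qquad\text{in }\R^{1+3}_{t,x},
\end{equation}
with small initial data
\begin{equation}\label{init}
(u,\partial_tu)|_{t=0}=d=(u_0,u_1).
\end{equation}
Greek indices run from $0$ to $3$, Latin indices from $1$ to $3$, and repeated indices are summed. The symmetric matrix $(g^{\alpha\beta}(u))$ depends smoothly on $u$ and equals $\operatorname{diag}(-1,1,1,1)$ at $u=0$. After a division we have $g^{00}\equiv-1$. We write $r=|x|$, $\omega=x/r$ and $\lra{s}=(1+s^2)^{1/2}$.

Yu \cite{Y2} proved that every solution with small $C_c^\infty$ data has modified scattering data. In the opposite direction, he constructed solutions with prescribed, sufficiently decaying scattering data \cite{Y1,Y3}. As we recall below, these two results concern different solutions, so they do not combine into a correspondence between the two kinds of data. We establish such a correspondence. We also remove the assumption of compact support, and the dependence of the smallness condition on the number of derivatives.

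\subsection{Background}
Small solutions of quadratic wave equations in $\R^{1+3}$ can blow up \cite{Jo}. They are global under the null condition of Klainerman \cite{Kl} and Christodoulou \cite{Ch}. For \eqref{qwe}, that condition is the vanishing of
\[
G(\omega):=\frac{dg^{\alpha\beta}}{du}(0)\,\wh\omega_\alpha\wh\omega_\beta,\qquad \wh\omega=(-1,\omega).
\]
In general \eqref{qwe} satisfies only the weak null condition of Lindblad and Rodnianski \cite{LR}. Global existence for small $C_c^\infty$ data is due to Lindblad \cite{Li2}, after the special cases \cite{Li1,Al2}. Keir \cite{Ke} gave another proof, which covers a larger class of equations.

The asymptotics near the light cone were studied by Deng and Pusateri \cite{DP} and then by Yu \cite{Y2}, whose main theorem is the closest predecessor of ours. For compactly supported data of size $\varepsilon<\varepsilon_N$, it produces an optical function, scattering data $\wh A(q,\omega)$ of class $C^N$, and an approximation of $u$ in terms of $\wh A$. The wave operators of \cite{Y1,Y3} require $\wh A=O(|q|^{-\gamma})$ as $q\to-\infty$, for some $\gamma>2$. However, if $G\not\equiv0$, the scattering data of a nonzero small solution with $C_c^\infty$ data never decay that fast. This was shown by Yu \cite{Y4}. Luk, Oh and Yu \cite{LOY} then computed the late-time tails of $u$ and $\wh A$, which typically have size $t^{-1+O(\varepsilon)}$ and $|q|^{-1+O(\varepsilon)}$. A theory that works in both directions must therefore admit slowly decaying scattering data, and with them slowly decaying Cauchy data.

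For the Einstein equations, global existence with slow decay was studied by Bieri \cite{Bi} and Shen \cite{Sh1,Sh2}. Kadar and Kehrberger \cite{KK} developed a scattering theory near spacelike infinity that allows infinite energy. We know of no earlier global existence theorem for \eqref{qwe} with an arbitrarily small rate of decay, and of no earlier proof that its scattering map is injective or locally onto.

\subsection{The geometric reduced system and the scattering data}
Let $q\approx r-t$ solve the eikonal equation
\begin{equation}\label{eik}
g^{\alpha\beta}(u)\partial_\alpha q\,\partial_\beta q=0,
\end{equation}
and put $\mu=\partial_tq-\omega^i\partial_iq$ and $U=ru$. As functions of $(s,q,\omega)$, with $s=\log r$, these are expected to approach a solution of the geometric reduced system of \cite{Y1},
\[
\partial_s(\mu U_q)=0,\qquad \partial_s\mu=\tfrac14G\mu^2U_q.
\]
Its solutions are $\mu U_q=-2A$, $\mu=A_1r^{-GA/2}$, where $A$ and $A_1$ depend only on $(q,\omega)$. Following \cite[Section 7.2]{Y2}, one relabels the light cones so that $A_1$ becomes $-2$. That is, one sets
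\begin{equation}\label{defF}
F_q=-2/A_1,\qquad \wh A(F(q,\omega),\omega)=A(q,\omega),
\end{equation}
and calls $\wh A$ the \emph{scattering data}.

This leaves a constant of integration for each $\omega$, namely the origin of retarded time. For data supported in $\{r\leq R\}$ the choice in \cite{Y2} is $F=q$ for $q\geq R$. For slowly decaying data $F-q$ need not have a limit as $q\to\infty$, and we extend that choice as follows. Let $\Pi_l$ be the projection onto spherical harmonics of degree $l$. Given $R\geq1$ and an integer $n\geq1$, we require
\begin{equation}\label{norm}
\cG(F-q)=0,\qquad\text{where}\quad \cG a:=\sum_{l\geq0}\Pi_l\,a(q_l,\cdot),\quad q_l=R(1+l)^n.
\end{equation}
If $a(q,\omega)=c(\omega)$ for $q\geq R$, then $\cG a=c$. So \eqref{norm} fixes the constant, and it reduces to the earlier choice when the data are supported in $\{r\leq R\}$.

\subsection{The main theorem}
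For $\beta\in\R$, let $\cD^\beta$ and $\cS^\beta$ be the Fr\'echet spaces of smooth pairs $d=(u_0,u_1)$ on $\R^3$, and of smooth functions $a$ on $\R\times\Sph$, for which all the norms
\[
\|d\|_k=\sum_{|\alpha|\leq k}\sup\lra{r}^{\beta+|\alpha|}\big(|\partial^\alpha u_0|+\lra{r}|\partial^\alpha u_1|\big),\qquad
\|a\|_k=\sum_{i+j\leq k}\sup\lra{q}^{\beta+i}|\partial_q^i\partial_\omega^ja|
\]
are finite. In the theorem, $f=\cO(\fm)$ means that $|(r\partial_r)^i(\lra{q}\partial_q)^j\partial_\omega^kf|\leq C_{ijk}\fm$ for all $i,j,k$, in the coordinates $(r,q,\omega)$. Smooth tame maps are recalled in Section \ref{s:tame}.

\begin{thm}\label{main}
Let $0<\sigma<1$ and $R\geq1$. There are an integer $n$ and a neighborhood $\cU$ of $0$ in $\cD^\sigma$ with the following properties.
\begin{enumerate}[\rm a)]
\item For $d\in\cU$, the problem \eqref{qwe}, \eqref{init} has a unique $C^\infty$ solution on $[0,\infty)\times\R^3$. There is a $C^\infty$ function $q$ with $\partial_tq<0$ that solves \eqref{eik} in $\Omega:=\{r\geq4\lra{q}\}$. In $\Omega$, the functions $(r,q,\omega)$ are coordinates and
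\[
u=\cO(r^{-\sigma}),\qquad \partial u=\cO(r^{-1}\lra{q}^{-\sigma}),\qquad q-(r-t)=\cO(r^{1-\sigma}).
\]
Outside $\Omega$ we have $|\partial^\alpha u|\leq C_\alpha(1+t+r)^{-\sigma-|\alpha|}$ for all $\alpha$.
\item There are functions $A\in\cS^\sigma$ and $A_1<0$, with $A_1+2\in\cS^{\sigma'}$ for all $\sigma'<\sigma$, such that in $\Omega$
\begin{gather*}
r\partial_tu=-A+\cO(r^{-\sigma}),\qquad \mu U_q=-2A+\cO(r^{-\sigma}),\\
\mu=A_1r^{-GA/2}\big(1+\cO(r^{-\sigma}\log r)\big).
\end{gather*}
\item Define $\wh A$ by \eqref{defF} and \eqref{norm}. The scattering map $S:d\mapsto\wh A$ is a bijection from $\cU$ onto a neighborhood of $0$ in $\cS^\sigma$. Both $S$ and the modified wave operator $S^{-1}$ are smooth tame maps.
\end{enumerate}
\end{thm}

For compactly supported data the asymptotic profile is explicit, and it determines the solution.

\begin{corm}\label{cor}
Let $d\in\cU$ be supported in $\{r\leq R\}$. Then $\wh A$ is $C^\infty$ and vanishes for $q\geq R$, and no other element of $\cU$ has scattering data $\wh A$. Define $\wh q(t,x)$ and $\wh u(t,x)$ by
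\[
t=r-R+\int_{\wh q}^Rr^{G(\omega)\wh A(q',\omega)/2}\,dq',\qquad
\wh u=-\frac1r\int_{\wh q}^R\wh A(q',\omega)\,r^{G(\omega)\wh A(q',\omega)/2}\,dq'.
\]
Then $|u-\wh u|\leq C\lra{r-t}r^{-1-\sigma}\log r$ throughout $\Omega$.
\end{corm}

\begin{rmk}
The range of $\sigma$ is sharp. Part b) fails for $\sigma=0$, and part c) fails for every $\sigma\geq1$; see Section \ref{s:sharp}. For $\sigma\leq1/2$ the data may have infinite energy.
\end{rmk}

\begin{rmk}
The set $\cU$ contains a ball for one of the norms $\|\cdot\|_k$. So only finitely many derivatives of the data need to be small, while the conclusions hold for all derivatives. In \cite{Y2}, the admissible size of the data depends on the number of derivatives in the conclusion.
\end{rmk}

\begin{rmk}
The theorem also applies to the time-reversed equation. Composing the two scattering maps gives a scattering operator from past to future null infinity, which is a local diffeomorphism of $\cS^\sigma$.
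\end{rmk}

\begin{rmk}
The function $\wh u$ is the profile of \cite[Section 7.2]{Y2}, written with the slow time $\log r$. For $C_c^\infty$ data and a fixed number of derivatives, the errors in \cite{Y2} gain a factor $t^{-1+C\varepsilon}$, and \cite{Y4,LOY} describe the interior tail. We gain $r^{-\sigma}\log r$, for any $\sigma<1$ fixed in advance, and do not recover those finer statements. For general $d\in\cU$ the light cones can move away from the flat ones by a power of $r$. Their position is determined by $\wh A$, by part c), but we give no closed formula for it.
\end{rmk}

\subsection{Outline of the proof}
In Section \ref{s:opt} we take the optical function as a coordinate. This gives a version of Alinhac's blow-up system \cite{Al1}. As in his work, we linearize it with a good unknown and solve it by the Nash--Moser theorem. Section \ref{s:lin} treats the linearized equation. A crude energy estimate, with a weight of the type used in \cite{Al2,Li2}, gives polynomial growth at a rate independent of the number of derivatives. A factorization at null infinity then improves this to the sharp decay. The plan of first proving a lossy estimate and then recovering decay, inside a Nash--Moser scheme, follows Hintz and Vasy \cite{HV}. Parts a) and b) are proved in Section \ref{s:glob}.

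In Section \ref{s:inv} we invert the derivative of $S$. As in \cite{LS,Y1}, we construct an approximate solution and remove its error by solving backward. Linearized solutions with zero radiation field are then shown to be parametrized by shifts $f(\omega)$ of retarded time. The normalization \eqref{norm} is designed so that the remaining equation for $f$ is a small smoothing perturbation of the identity. Section \ref{s:app} contains the proof of Corollary \ref{cor} and the counterexamples.

\section{Preliminaries}

\subsection{Notations}
We fix $\sigma\in(0,1)$ and put $\eta=\min\{\sigma,1-\sigma\}/10$. Constants may depend on $\sigma$, $R$ and $g$. We use the retarded time $z=-q$, and regard elements of $\cS^\beta$ as functions of $(z,\omega)$. From now on $\nabla$, $\Delta$, $\partial_r=\omega\cdot\nabla$, $\partial_z$ and the corresponding subscripts denote derivatives in the coordinates $(z,x)$.

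Choose a smooth convex function $f_*$ on $[0,\infty)$ that is constant near $0$ and satisfies $f_*(s)=s$ for $s\geq1/2$. Set
\[
\tau(z,x)=z+\jz f_*(r/\jz),\qquad X=\{(z,x):\tau\geq0\}.
\]
Then $1/2\leq\tau_z\leq3/2$ and $|\nabla\tau|\leq1$, and $(\tau,x)$ identifies $X$ with $[0,\infty)\times\R^3$. We write $\Box$ for the flat wave operator in the coordinates $(\tau,x)$. Our weights are
\[
\rho=(1+z^2+r^2)^{1/2},\qquad \lambda=\rho/\jz,\qquad \vartheta=\jz^{-\eta}+\lambda^{-\eta}.
\]
On $X$ we have $\rho\sim1+\tau+r$ and $\jz\sim\lra{\tau-r}$.

For $c=2,3,4,5$ let $W_c=\{r\geq c\jz\}$. Let $\chi_c\in[0,1]$ be a smooth function of $r/\jz$ that is supported in the interior of $W_c$ and equals $1$ near $W_{c+1}$. On $W_2$ we have $\tau=z+r>0$, $\rho\sim r$ and
\begin{equation}\label{box}
\Box w=\Delta w-2r^{-1}\partial_r(rw_z).
\end{equation}
Outside $W_5$ we have $\lambda\sim\vartheta\sim1$, so there every derivative gains a factor $\rho^{-1}$ in the classes defined next.

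Let $\fm$ be a sum of products of powers of $\rho$, $\jz$ and $\log2\lambda$. We denote by $\cO(\fm)$ the space of smooth functions on $X$, or on $W_c$, with finite norms
\[
\|f\|_k=\sum_{j+|\alpha|\leq k}\sup\,\fm^{-1}\jz^j\rho^{|\alpha|}|\partial_z^j\nabla^\alpha f|,\qquad k\geq0.
\]
We also write $f=\cO(\fm)$ for $f\in\cO(\fm)$. Note that $\cO(\fm_1+\fm_2)=\cO(\fm_1)+\cO(\fm_2)$. On $W_c$, integration in $z$ at fixed $x$ gives
\begin{equation}\label{intz}
\int_0^z\cO(\rho^\alpha\jz^{-\gamma})=\cO(\rho^\alpha\jz^{1-\gamma})\quad(\gamma<1),\qquad
\int_0^z\cO(\rho^\alpha\jz^{-1}\vartheta)=\cO(\rho^\alpha).
\end{equation}
We shall use the following spaces on $X$, with their natural norms:
\begin{gather*}
\cC=\cO(\rho^{-\sigma}\jz^{-1}\vartheta),\qquad \cF=\cO(\rho^{-1-\sigma}\jz^{-1}\vartheta),\qquad
\cV=\{v\in\cO(\rho^{-\sigma}):v_z\in\cC\},\\
\cP=\{p=\chi_2P/r+p':\ P\in\cS^\sigma,\ p'\in\cO(\rho^{-1-\sigma})\}.
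\end{gather*}
For $p\in\cP$, the letter $P$ always denotes $\lim_{r\to\infty}rp$.

\subsection{Commuting vector fields}
Let $Z$ be any of the translations, rotations, boosts and the scaling field in the coordinates $(\tau,x)$. Then $\Box Z=(Z+c_Z)\Box$, where $c_Z$ is a constant. Each $Z$ has the form $\cO(\jz)\partial_z+\cO(\rho)\nabla$. Conversely, by the usual identities, $\jz\partial_z$ and $\rho\nabla$ are combinations of the $Z$ with coefficients in $\cO(1)$. So the norms of $\cO(\fm)$ can be computed with the products $Z^I$. Since $\partial_z=\tau_z\partial_\tau$, and since $[Z,\rho\nabla]$ is again such a combination,
\begin{equation}\label{comm}
[Z,\partial_z]=\cO(1)\partial_z+\cO(1)\nabla,\qquad [Z,\nabla]=\cO(\lambda^{-1})\partial_z+\cO(1)\nabla.
\end{equation}

\subsection{A key theorem and a convention}\label{s:tame}
We use the terminology of Hamilton \cite{Ha}. A continuous map $\Psi$ between graded Fr\'echet spaces is tame if locally $\|\Psi(x)\|_k\leq C_k(1+\|x\|_{k+k_0})$ for all large $k$, with $k_0$ independent of $k$. It is smooth tame if it is smooth and all its derivatives are tame.

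\begin{cthm}[{\cite[Part III, Theorems 1.1.1 and 3.3.1]{Ha}}]\label{NM}
Let all the spaces below be tame Fr\'echet spaces.
\begin{enumerate}[\rm a)]
\item Let $\Psi$ be smooth tame near $0$. Suppose that $D\Psi(x)$ is bijective for $x$ near $0$, and that $(x,f)\mapsto D\Psi(x)^{-1}f$ is smooth tame. Then $\Psi$ has a smooth tame local inverse.
\item Let $\Psi(x,d)$ be smooth tame near $(0,0)$, with $\Psi(0,0)=0$. Suppose that there are smooth tame maps $V(x,d)f$, linear in $f$, and $Q(x,d)\{f',f\}$, bilinear in $(f',f)$, such that
\[
D_x\Psi(x,d)V(x,d)f=f+Q(x,d)\{\Psi(x,d),f\}.
\]
Then there is a smooth tame map $d\mapsto x(d)$ near $0$ with $x(0)=0$ and $\Psi(x(d),d)=0$.
\end{enumerate}
\end{cthm}

Our spaces are tame. Indeed, cover $X$ or $W_c$, with bounded overlap, by boxes of size comparable to $\jz\times\rho^3$. Rescale them to unit cubes, or to half cubes at the boundary. A partition of unity, Seeley extension and Fourier series then exhibit $\cO(\fm)$ as a tame direct summand of a space of rapidly decreasing sequences. The same argument applies to $\cD^\beta$ and $\cS^\beta$, and $\cP$ is a product of such spaces. Finally, by \eqref{intz}, the map $v\mapsto(v,v_z)$ from $\cV$ to $\cO(\rho^{-\sigma})\times\cC$ has the tame left inverse
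\[
(v_1,v_2)\mapsto(1-\chi_2)v_1+\chi_2\Big(v_1(0,x)+\int_0^zv_2\Big).
\]
Working on the same boxes, one obtains the usual interpolation inequalities. One also sees that products, compositions with smooth functions, and composition with and inversion of diffeomorphisms close to the identity are smooth tame operations \cite[Section II.2]{Ha}.

The word \emph{small} will mean small in one fixed norm. We strengthen this requirement only finitely many times. A linear operator $V(c)$ that depends on small coefficients $c$ is called \emph{tame} if
\begin{equation}\label{tame}
\|V(c)f\|_k\leq C_k\big(\|f\|_{k+k_0}+\|c\|_{k+k_0}\|f\|_{k_0}\big)\qquad\text{for all }k.
\end{equation}
If a smooth tame family of linear maps $L(c)$ has inverses $V(c)$ satisfying \eqref{tame}, then $V$ is smooth tame. This follows from the identity $V(c)-V(c')=V(c)(L(c')-L(c))V(c')$.

Every assertion below that a linear operation maps one of our spaces into another includes the estimate \eqref{tame}. This estimate is preserved by finite compositions. It needs an argument only when we induct on the number of derivatives, and there we always obtain inequalities of the form
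\begin{equation}\label{ind}
X_k\leq C_k\Big(\|f\|_{k+k_0}+\|c\|_{k+k_0}\|f\|_{k_0}+\sum_{j<k}(1+\|c\|_{k-j+k_0})X_j\Big).
\end{equation}
By interpolation, these imply a bound of the form \eqref{tame} for $X_k$.

\subsection{Transport equations}

\begin{lem}\label{transport}
On $W_c$ let $\mathsf D=r\partial_r+r\,\mathsf b\cdot\nabla+\mathsf a$, where $\mathsf b\in\cO(\rho^{-\sigma})$ and $\mathsf a\in\cO(1)$ are small. Consider the equation $\mathsf Dy=f$ with $f=\cO(\fm)$ and $\fm=\lambda^\alpha\jz^\beta$.
\begin{enumerate}[\rm a)]
\item If $\alpha\geq\eta$ and $y|_{\partial W_c}\in\cS^{-\beta}$, then $y=\cO(\fm)$.
\item If $\alpha\leq-\eta$, there is exactly one solution in $\cO(\fm)$. We call it the solution from infinity.
\item Suppose that $\mathsf a=\cO(\rho^{-\sigma})$. Then a solution of $\mathsf Dy=0$ that tends to zero as $r\to\infty$ vanishes. If $\alpha=-\sigma$ and $y|_{\partial W_c}\in\cS^{-\beta}$, then $y=y_\infty+\cO(\fm)$ with $y_\infty\in\cS^{-\beta}$, and every such $y_\infty$ occurs. The same holds with $\fm\log2\lambda$ in place of $\fm$.
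\end{enumerate}
\end{lem}

\begin{proof}
Use the coordinates $s=\log(r/\jz)$, $\arcsinh z$ and $\omega$. In them $W_c$ is a product, our norms are weighted $C^k$ norms, and $\lambda\sim e^s$. Since $\mathsf D$ commutes with functions of $z$, we may take $\beta=0$. After division by the coefficient of $\partial_s$, the operator is $\partial_s+\mathsf b'\cdot\partial_\omega+\mathsf a'$, with $\mathsf b'=\cO(e^{-\sigma s})$ and $|\mathsf a'|\leq\eta/2$.

Apply $k$ of the fields $\partial_s$, $\jz\partial_z$ and the rotations. The vector $y^{(k)}$ of derivatives of order $k$ satisfies, along each characteristic,
\[
\Big|\frac{d}{ds}y^{(k)}\Big|\leq\Big(\frac\eta2+C_ke^{-\sigma s}\Big)|y^{(k)}|+C_k\Big(|f^{(\leq k)}|+\sum_{j<k}\|(\mathsf a',\mathsf b')\|_{k-j+1}|y^{(j)}|\Big).
\]
The term $C_ke^{-\sigma s}$ is integrable. So Gronwall's inequality gives \eqref{ind}, forward in $s$ in case a) and backward in $s$ in case b). In a), the $s$-derivatives on the boundary are computed from the equation. In b), existence follows by cutting off $f$ and passing to the limit, and uniqueness holds because homogeneous solutions decay no faster than $e^{-\eta s/2}$.

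In c), a homogeneous solution changes by a bounded factor along each characteristic, which proves the first claim. For the second, a) gives $y=\cO(\lambda^\eta)$. The equation then gives $\partial_sy=\cO(\lambda^{\eta-\sigma})$, so $y=\cO(1)$. Hence $\partial_sy=\cO(\fm)$, and we integrate. To prescribe $y_\infty$, solve for $y-y_\infty$ from infinity.
\end{proof}

\subsection{Pointwise bounds for the flat wave equation}

\begin{lem}\label{flat}
\begin{enumerate}[\rm a)]
\item Let $\beta<1$. If $\Box w=\cO(\rho^{-1-\beta}\jz^{-1}\vartheta)$ and the Cauchy data of $w$ lie in $\cD^\beta$, then $w=\cO(\rho^{-\beta})$.
\item Let $0\leq\gamma<\min\{\beta,1\}$ and $f=\cO(\rho^{-2-\beta}\lambda^\gamma)$. Then $\Box w=f$ has a solution with $w=\cO(\rho^{-\beta})$ and $w_z=\cO(\rho^{-1-\beta}\lambda^\gamma)$. It is the only solution for which $|w|+\rho|w_z|+\rho|\nabla w|\to0$ as $\rho\to\infty$.
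\end{enumerate}
\end{lem}

\begin{proof}
The hypotheses are preserved by commutation with $Z$, so it suffices to bound $|w|$. The fundamental solutions have a sign, so we may replace the source by a radial majorant.

a) By Kirchhoff's formula, the data contribute at most
\[
C(r^{-1}+\lra{r}^{-1})\int_{|\tau-r|}^{\tau+r}\lra{\xi}^{-\beta}d\xi
+\frac{C}{r\tau}\int_{|\tau-r|}^{\tau+r}\xi\lra{\xi}^{-\beta}d\xi\lesssim\rho^{-\beta}.
\]
The source contributes at most
\[
\frac Cr\int_{|\tau-r|}^{\tau+r}\lra{\xi}^{-\beta}\int_{-\xi}^{\xi}\big(\lra{\zeta}^{-1-\eta}+\lra{\zeta}^{\eta-1}\lra{\xi}^{-\eta}\big)\,d\zeta\,d\xi\lesssim\rho^{-\beta}.
\]

b) First let $f$ have compact support in $X$. The advanced solution then has compact support, and
\[
|w|\lesssim\frac1r\int_{\tau-r}^{\tau+r}\lra{\zeta}^{-\gamma}d\zeta\int_{\tau+r}^\infty\lra{\xi}^{-1-\beta+\gamma}d\xi\lesssim\rho^{-\beta}.
\]
On $W_2$, we integrate $2\partial_r(rw_z)=r(\Delta w-f)$ from $r=\infty$ to obtain the bound for $w_z$. For general $f$, cut off at $\rho\sim T$ and let $T\to\infty$. Uniqueness follows from Kirchhoff's formula with data at time $\tau=T\to\infty$.
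\end{proof}

\section{The equation in optical coordinates}\label{s:opt}

In this section we rewrite \eqref{qwe} as a system for functions on $X$, and we linearize that system. The outcome is Lemma \ref{linear}. It reduces the linearized system to one wave equation, up to terms that vanish at solutions.

\subsection{The blow-up system}
We describe the level sets of $z$ as graphs $t=\phi(z,x)$. The unknowns $v$ and $p$ will be the values of $u$ and $\partial_tu$ on these graphs. For arbitrary functions $(v,p,\phi)$, with $g$ evaluated at $v$, define
\begin{gather*}
J=\phi_z,\qquad \ell^i=g^{ij}\phi_j-g^{0i},\qquad \ell=\ell^i\nabla_i,\qquad K=2\ell+g^{ij}\phi_{ij},\\
E=-1-2g^{0i}\phi_i+g^{ij}\phi_i\phi_j,\qquad T=g^{ij}v_{ij}-Kp,\qquad \Theta=v_z-pJ.
\end{gather*}
Suppose that $J>0$ and $\Theta=0$, and define $u$ by $u(\phi(z,x),x)=v(z,x)$. The chain rule gives $\partial_tu=p$, $\partial_iu=v_i-\phi_ip$ and
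\begin{equation}\label{chain}
g^{\alpha\beta}\partial_\alpha z\,\partial_\beta z=E/J^2,\qquad
g^{\alpha\beta}\partial_\alpha\partial_\beta u=\cN:=T+Ep_z/J.
\end{equation}
Where $E$ vanishes identically we read $\cN$ as $T$. There the system contains no division by $J$.

Let $E'$ and $T'$ be obtained from $E$ and $T$ by replacing $g^{\alpha\beta}$ with $dg^{\alpha\beta}/du$. Put
\[
M=2\ell+E'p,\qquad \Lambda=g^{ij}\nabla_i\nabla_j+T',\qquad b=\Lambda p.
\]
For a variation $(\dot v,\dot p,\dot\phi)$, the good unknown is $\psi=\dot v-p\dot\phi$. Substituting $\dot v=\psi+p\dot\phi$, we find
\begin{equation}\label{var}
\dot E=M\dot\phi+E'\psi,\qquad \dot T=\Lambda\psi+b\dot\phi-K\dot p,\qquad \dot\Theta=\psi_z+p_z\dot\phi-J\dot p.
\end{equation}

\subsection{Construction of the optical function}
From now on $(v,p)\in\cV\times\cP$ is small. We determine $\phi=\tau+h$ from $v$ by solving
\begin{equation}\label{gauge}
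2(1-\chi_2)h_r+\chi_2E=0\quad\text{in }W_2,\qquad h|_{\partial W_2}=0.
\end{equation}

\begin{lem}\label{lemh}
Equation \eqref{gauge} has a small solution $h\in\cO(\rho^{1-\sigma})$, which is a smooth tame function of $v$ and vanishes for $v=0$.
\end{lem}

\begin{proof}
The map that sends $(v,h)$ to $v$, the left side of \eqref{gauge} and $h|_{\partial W_2}$ is smooth tame, with values in $\cV\times\cO(\rho^{-\sigma})\times\cS^{\sigma-1}$. The derivative of the left side with respect to $h$ is $2(1-\chi_2)\partial_r+2\chi_2\ell$. It is inverted by Lemma \ref{transport}a) with $\alpha=1-\sigma$. Theorem \ref{NM}a) applies.
\end{proof}

The function $h$ vanishes near $\partial W_2$, and we extend it by zero. We have $E=0$ in $W_3$. The variation $\dot\phi$ induced by $\dot v=\psi+p\dot\phi$ is the solution of
\begin{equation}\label{dotphi}
\big(2(1-\chi_2)\partial_r+\chi_2M\big)\dot\phi=-\chi_2E'\psi,\qquad \dot\phi|_{\partial W_2}=0,
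\end{equation}
extended by zero. On $W_2$ the definitions give
\begin{equation}\label{coef}
\begin{gathered}
\ell=\partial_r+\cO(\rho^{-\sigma})\nabla,\qquad
K=2r^{-1}\partial_r\,r+\cO(\rho^{-\sigma})\nabla+\cO(\rho^{-1-\sigma}),\\
E'=G+\cO(\rho^{-\sigma}),\qquad T'=\cO(\rho^{-2}\jz^{-\sigma}),\qquad b=\cO(\rho^{-3}\jz^{-\sigma}).
\end{gathered}
\end{equation}
All the $\cO$ terms here are small. Thus Lemma \ref{transport} applies to $r\ell$, to $rM/2$ and to $r^2Kr^{-1}/2$, and its part c) applies to the first and the last of these.

Outside $W_5$ we have $J=\tau_z+\cO(\rho^{-\sigma})\sim1$. Since $\partial_r(rp)=\cO(\rho^{-1-\sigma})$ on $W_2$, it follows that
\[
(v,p)\mapsto(\cN,\Theta)\in\cO(\rho^{-2-\sigma})\times\cC
\]
is a smooth tame map.

\subsection{The Jacobian}
The smallness of $(v,p)$ does not prevent $J$ from vanishing in $W_5$. We therefore introduce a positive substitute, which agrees with $J$ when $\Theta=0$. Let $J^\sharp$ solve $MJ^\sharp=0$ in $W_3$, with $J^\sharp=J$ on $\partial W_3$, and set
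\[
\tJ=(1-\chi_3)J+\chi_3J^\sharp,\qquad \delta=J-\tJ.
\]

\begin{lem}\label{jac}
We have $\tJ>0$ and $\tJ^{\pm1}=\tau_z^{\pm1}+\cO(\jz^{-\sigma}\lambda^\eta)$. On $W_4$,
\begin{equation}\label{logJ}
\log\tJ=-\tfrac12GP\log(r/\jz)+\Xi_0(z,\omega)+\cO(\rho^{-\sigma}\log2\lambda),\qquad \Xi_0\in\cS^\sigma.
\end{equation}
The remainders and $\Xi_0$ are smooth tame functions of $(v,p)$ that vanish at $0$. Moreover,
\begin{equation}\label{delta}
\delta=-\chi_3M^{-1}(E'\Theta)=\cO(\rho^{1-\sigma}\jz^{-1}),
\end{equation}
where $M^{-1}$ solves the transport equation with zero data on $\partial W_3$.
\end{lem}

\begin{proof}
Positivity propagates from $\partial W_3$. For the first estimate, apply Lemma \ref{transport}a) to
\[
(2\ell\pm E'p)\big((J^\sharp)^{\pm1}-1\big)=\mp E'p=\cO(\rho^{-1}\jz^{-\sigma}).
\]
Next, $2\ell\log J^\sharp=-E'p$ and \eqref{coef} give
\[
r\ell\big(\log J^\sharp+\tfrac12GP\log(r/\jz)\big)=\cO(\rho^{-\sigma}\log2\lambda),
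\]
so \eqref{logJ} follows from Lemma \ref{transport}c). Finally, differentiating $E=0$ in $z$ gives $MJ=-E'\Theta$ in $W_3$, by \eqref{var}. This proves \eqref{delta}.
\end{proof}

\subsection{The linearized operator}
Put $m=p_z/\tJ$ and
\begin{equation}\label{defL}
L\psi=\tJ\Lambda\psi+E'p_z\psi-\tJ K(\psi_z/\tJ)+E\,(\psi_z/\tJ)_z.
\end{equation}
For $v=p=0$ we have $L=\tau_z\Box$, by \eqref{chain}. On $W_4$ we have $E=0$ and $M\tJ=0$, so
\begin{equation}\label{LW}
\tJ K\tJ^{-1}=K+E'p,\qquad L\psi=\tJ\Lambda\psi+E'p_z\psi-(K+E'p)\psi_z.
\end{equation}

\begin{lem}\label{linear}
Let $(\dot v,\dot p)$ be a smooth variation, let $\dot\phi$ be the induced variation of $\phi$, and put $\varpi=\dot p-m\dot\phi$. Then
\begin{equation}\label{linsys}
\dot\cN=(\Lambda+mE')\psi-K\varpi+E\varpi_z/\tJ+\tb\dot\phi,\qquad
\dot\Theta=\psi_z-\tJ\varpi-\delta\dot p,
\end{equation}
where
\begin{equation}\label{tb}
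\tJ\,\tb=\cN_z-(\Lambda+mE')\Theta-(b+mM)\delta.
\end{equation}
In particular, if $\cN=\Theta=0$, then $\delta=\tb=0$, and $\dot\cN=\dot\Theta=0$ implies $L\psi=0$.
\end{lem}

\begin{proof}
The formula for $\dot\Theta$ is \eqref{var}. Define $\tb=b-Km+mE'p+Em_z/\tJ$. Since $K(m\dot\phi)=(Km)\dot\phi+2m\ell\dot\phi$, it follows from \eqref{var} that every variation of $(v,p,\phi)$ satisfies
\begin{equation}\label{alg}
\dot T+m\dot E+E(\dot p_z-m\dot\phi_z)/\tJ=(\Lambda+mE')\psi-K\varpi+E\varpi_z/\tJ+\tb\dot\phi.
\end{equation}
In our situation the left side is $\dot\cN$. Indeed $\tJ=J$ outside $W_3$, and $E=\dot E=0$ in $W_3$.

To prove \eqref{tb}, apply \eqref{alg} to the variation $(v_z,p_z,J)$. Its left side is then $\cN_z$, while $\psi=\Theta$ and $\varpi=-m\delta$. Since $\delta$ is supported in the interior of $W_3$, where $E=0$, we get
\[
\cN_z=(\Lambda+mE')\Theta+K(m\delta)+\tb(\tJ+\delta),\qquad K(m\delta)+\tb\delta=(b+mM)\delta.\qedhere
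\]
\end{proof}

\section{Estimates for the linearized equation}\label{s:lin}

The goal of this section is the following proposition. We prove an energy estimate in Section \ref{s:energy} and improve the decay in Section \ref{s:decay}.

\begin{prop}\label{propL}
Let $(v,p)\in\cV\times\cP$ be small.
\begin{enumerate}[\rm a)]
\item The map $\psi\mapsto\big(L\psi,(\psi,\partial_\tau\psi)|_{\tau=0}\big)$ is a bijection from $\cV$ onto $\cF\times\cD^\sigma$, with a tame inverse.
\item There is a fixed integer $N\geq2$ with the following properties. For $f\in\cO(\rho^{-N})$, the equation $L\psi=f$ has a solution $\psi\in\cO(\rho^{-2})$, given by a tame linear operator. Also, $L$ is injective on $\cO(\rho^{-N})$.
\end{enumerate}
\end{prop}

\subsection{Structure of the operator}
It is clear from \eqref{LW}, \eqref{coef} and Lemma \ref{jac} that $L:\cV\to\cF$ is a smooth tame family. The same formulas show that $L=\tau_z(\Box+\cB)$, where $\cB$ is a sum of terms
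\begin{equation}\label{classB}
\cO(\rho^{-1-\sigma})\partial_zZ+\cO(\rho^{-1}\jz^{-\sigma}\lambda^\eta)\nabla Z^{\leq1}
+\cO(\rho^{-1}\jz^{-\sigma})\partial_z+\cO(\rho^{-1}\jz^{-1-\sigma}).
\end{equation}
Here $Z^{\leq1}$ stands for $1$ or $Z$. By \eqref{comm} and the inequalities $\jz^{-\sigma}\lambda^{\eta-1}\leq\rho^{-\sigma}\leq\jz^{-\sigma}$, the class \eqref{classB} is preserved by commutation with $Z$. Hence
\begin{equation}\label{commuted}
(\Box+\cB)Z^I\psi=\sum_{|I'|\leq|I|}c_{I,I'}Z^{I'}(L\psi/\tau_z)+\sum_{|I'|<|I|}\cB_{I,I'}Z^{I'}\psi.
\end{equation}
The $c_{I,I'}$ are constants. Each $\cB_{I,I'}$ has the form \eqref{classB}, and involves at most $|I|-|I'|$ derivatives of the coefficients of $\cB$. Note also that
\begin{equation}\label{Bmap}
\psi=\cO(\rho^{-\beta})\quad\Longrightarrow\quad\cB\psi=\cO(\rho^{-1-\beta}\jz^{-1-\sigma}).
\end{equation}

\subsection{The energy estimate}\label{s:energy}
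Put $a^{ij}=\tJ g^{ij}$ and $e=E/\tJ$. Then
\[
L=a^{ij}\nabla_i\nabla_j-2\ell\,\partial_z+e\,\partial_z^2+\cO(\rho^{-1})\partial_z+\cO(\rho^{-1}\jz^{-1}),
\]
where $\ell\,\partial_z=\ell^i\nabla_i\partial_z$. The principal symbol is $\tJ$ times the quadratic form $g^{\alpha\beta}$, evaluated at the covector $(\xi_z/\tJ,\ \xi_i-\phi_i\xi_z/\tJ)$. So $L$ is a wave operator of a Lorentzian metric.

Let $\mu_0(z)$ increase from $1$ to $2$, with $\mu_0'$ a constant multiple of $\jz^{-1-\sigma}$. Define
\[
\varrho=3+2\tau+\lra{r},\qquad \theta=\mu_0\log\varrho+\tfrac12\arcsinh z,\qquad \nu=\mu_0'\log\varrho+\tfrac12\jz^{-1}.
\]
Then
\begin{equation}\label{theta}
d\theta=\mu_0\varrho^{-1}d\varrho+\nu\,dz,\qquad \tfrac12\log\rho-C\leq\theta\leq\tfrac52\log\rho+C.
\end{equation}
We use the vector field $\mathsf Q=\mathsf Q[\psi]$ whose pairing with a covector $\xi$ is
\[
\mathsf Q(\xi)=\xi_z\big(a^{ij}\psi_i\psi_j-e\psi_z^2+\rho^{-1}\jz^{-1}\psi^2\big)+2\xi_i\big(\ell^i\psi_z^2-a^{ij}\psi_j\psi_z\big),
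\]
and the density
\[
\fe[\psi]=\nu\tJ|\nabla\psi|^2+\rho^{-1}\psi_z^2+\rho^{-1}\jz^{-2}\psi^2.
\]

\begin{lem}\label{current}
The covector $d\theta$ is timelike on $X$. On $\{\tau=0\}$ the covector $d\tau$ is timelike, with the same orientation, and $\mathsf Q(d\tau)\geq0$. Moreover,
\[
\mathsf Q(d\theta)\gtrsim\fe[\psi],\qquad |\dv\mathsf Q|\lesssim\fe[\psi]+\rho|L\psi|^2.
\]
Every operator $\cB'$ of the form \eqref{classB} satisfies
\begin{equation}\label{Benergy}
\rho|\cB'\psi|^2\lesssim\rho^{-\sigma}\sum_Z\fe[Z\psi]+\fe[\psi].
\end{equation}
\end{lem}

\begin{proof}
First work outside $W_4$, where $\nu\sim\rho^{-1}$. For the flat metric, $d\varrho$ is uniformly timelike and $dz$ is causal, both with the orientation of $d\tau$. So $\rho\,d\theta$ is bounded and uniformly timelike. Apart from the term with $\psi^2$, the field $\mathsf Q$ is a small perturbation of a positive multiple of the flat energy current. This proves the claims about $d\tau$, and the claims about $d\theta$ in this region.

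On $W_4$ we have $e=0$, $\nabla\theta=\theta_r\omega$, $2\leq\varrho\theta_r/\mu_0\leq3$ and $\theta_z=2\mu_0/\varrho+\nu$. By Lemma \ref{jac}, $|\tJ-1|/\rho$ is at most a small multiple of $\jz^{-1}$. Hence $\tJ\theta_r\leq\frac32\theta_z$. Up to small relative errors, the principal symbol at $d\theta$ is $\tJ\theta_r^2-2\theta_r\theta_z<0$, and
\[
\mathsf Q(d\theta)=\theta_z\tJ|\nabla\psi|^2+2\theta_r\psi_z^2-2\theta_r\tJ\psi_r\psi_z+\theta_z\rho^{-1}\jz^{-1}\psi^2.
\]
The cross term is at most $\sqrt3/2$ times the sum of the first two terms. This gives the lower bound.

A direct computation gives
\begin{align*}
\dv\mathsf Q={}&-2\psi_z(a^{ij}\psi_{ij}-2\ell^i\psi_{iz}+e\psi_{zz})+a^{ij}_z\psi_i\psi_j-2(\nabla_ia^{ij})\psi_j\psi_z\\
&+(2\nabla_i\ell^i-e_z)\psi_z^2+\partial_z(\rho^{-1}\jz^{-1}\psi^2).
\end{align*}
By Lemma \ref{jac}, we have $|a_z|\lesssim\nu\tJ$ and $|\nabla a|^2\lesssim\tJ^2\rho^{-2}\log^22\lambda\lesssim\nu\tJ/\rho$. Also $|\nabla\ell|+|e_z|\lesssim\rho^{-1}$. The bound for $\dv\mathsf Q$ follows from the Cauchy--Schwarz inequality.

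Finally, \eqref{Benergy} follows term by term. For the second term in \eqref{classB} we use $\nu\tJ\gtrsim\jz^{-1}\lambda^{-\eta}$ and $\sigma+3\eta\leq1$.
\end{proof}

The sets $X_T=\{\theta\leq T\}\subset X$ are compact and are bounded by two spacelike hypersurfaces. By the standard linear theory, $L\psi=f$ can be solved uniquely in $X_T$, either forward from $\{\tau=0\}$ or backward from $\{\theta=T\}$. In particular, the forward Cauchy problem has a unique smooth solution on $X$.

\begin{lem}\label{crude}
Proposition \ref{propL}b) holds. There is also a fixed $N_0$ such that the solution of the forward problem, with source in $\cF$ and data in $\cD^\sigma$, lies in $\cO(\rho^{N_0})$.
\end{lem}

\begin{proof}
Let $\kappa\geq20$ be a large constant, and let $\Upsilon(\theta)$ satisfy $\Upsilon'\geq\kappa$. Integrate $\dv(e^{\mp\Upsilon}\mathsf Q)$ over $X_T$. We use the upper sign for the forward problem, and the lower sign when $\psi$ vanishes near $\{\theta=T\}$. Lemma \ref{current} gives
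\begin{equation}\label{energy}
\int_{X_T}e^{\mp\Upsilon}\Upsilon'\fe[\psi]\leq C\int_{X_T}e^{\mp\Upsilon}\rho|L\psi|^2+C\,\mathrm I.
\end{equation}
Here $C$ does not depend on $\Upsilon$ or $T$. The term $\mathrm I$ is the flux of $e^{-\Upsilon}\mathsf Q$ through $\{\tau=0\}$ in the forward case, and is zero in the backward case.

Apply \eqref{energy} to $Z^I\psi$ for $|I|=k$, and use \eqref{commuted} and \eqref{Benergy}. The only terms of top order on the right are bounded by
\[
C_k\int_{X_T}e^{\mp\Upsilon}\rho^{-\sigma}\sum_{|I|=k}\fe[Z^I\psi].
\]
The constant $C_k$ involves just one derivative of the coefficients of $\cB$. By \eqref{theta}, $\rho^{-\sigma}\lesssim e^{-\sigma\theta/3}$. So these terms are absorbed if we take $\Upsilon'=\kappa+\kappa_ke^{-\sigma\theta/3}$ with $\kappa_k$ large. For this choice $e^{\Upsilon}$ is comparable to $e^{\kappa\theta}$, with constants depending on $k$. The essential point is that $\kappa$ does not depend on $k$.

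We thus obtain \eqref{ind} for
\[
X_k=\sum_{|I|=k}\Big(\int e^{\mp\kappa\theta}\fe[Z^I\psi]\Big)^{1/2}.
\]
In the forward case the Cauchy data of $Z^I\psi$ are computed from the equation and lie in $\cD^\sigma$. In the backward case we take $L\psi\in\cO(\rho^{-N})$ with $N\geq2\kappa$. Sobolev's inequality on the boxes of Section \ref{s:tame} and \eqref{theta} give $\psi=\cO(\rho^{5\kappa/4})$ in the forward case, and $\psi=\cO(\rho^{-\kappa/4})$ in the backward case.

For existence in b), cut off $f$ at $\rho\sim T'$, solve backward from zero data, and let $T'\to\infty$. The solutions converge, by the same estimate with $N$ increased by one. For injectivity, apply the backward estimate to a cutoff of $\psi\in\cO(\rho^{-N})$. The commutator of $L$ with the cutoff contributes $o(1)$ as $T'\to\infty$.
\end{proof}

\subsection{Improved decay}\label{s:decay}
We now prove Proposition \ref{propL}a). Let $L\psi=f\in\cF$, with data in $\cD^\sigma$, and suppose that $\psi=\cO(\rho^{-\beta})$ for some $\beta\leq\sigma$. Put $a=GP$ and $D_a=2r\partial_r+a$. By \eqref{LW}, \eqref{coef} and Lemma \ref{jac}, on $W_4$ we have
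\begin{equation}\label{model}
D_a(r\psi_z)-a_z\,r\psi=-r^2f+\cO(\rho^{1-\beta}\jz^{-1}\lambda^{-\sigma}).
\end{equation}

We claim that $\psi=\cO(\rho^{-\beta'})$ for $\beta'=\min\{\sigma,\beta+\eta\}$. Let $Y$ solve $D_aY=r\psi$ in $W_4$, with $Y=0$ on $\partial W_4$. Then $Y=\cO(\rho^{1-\beta})$ by Lemma \ref{transport}a). Since $a$ does not depend on $r$, the left side of \eqref{model} factors:
\[
D_a\partial_zD_aY-a_zD_aY=D_a^2Y_z.
\]
Two more applications of Lemma \ref{transport}a) give
\[
Y_z=\cO\big(\rho^{1-\sigma}\jz^{-1}\vartheta+\rho^{1-\beta}\jz^{-1}\lambda^{-2\eta}\big).
\]

Now set $w=\psi-\chi_4aY/r$, which has the same Cauchy data as $\psi$. We estimate $\Box w$ in two ways. On $W_5$ we have $w=2Y_r$, so \eqref{box} gives
\[
\Box w\in\cF+\cO(\rho^{-1-\beta}\jz^{-1}\lambda^{-2\eta}).
\]
Outside $W_5$ this bound is trivial. On the other hand, $\chi_4aY/r=\cO(\rho^{-\beta}\jz^{-\sigma})$, so \eqref{Bmap} gives
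\[
\Box w\in\cF+\cO(\rho^{-1-\beta}\jz^{-1-\sigma}).
\]
Since $\min\{\lambda^{-2\eta},\jz^{-\sigma}\}\leq\lambda^{-\eta}\jz^{-\sigma/2}\leq\rho^{-\eta}\jz^{-\eta}$, the two bounds imply $\Box w=\cO(\rho^{-1-\beta'}\jz^{-1}\vartheta)$. Hence $w=\cO(\rho^{-\beta'})$ by Lemma \ref{flat}a). Finally,
\[
\big(2r\partial_r+(1-\chi_4)a\big)Y=rw,
\]
so $Y=\cO(\rho^{1-\beta'})$ and $\psi=\cO(\rho^{-\beta'})$. This proves the claim.

Starting from Lemma \ref{crude}, we reach $\beta=\sigma$ in a fixed finite number of steps. Then \eqref{model} reads $D_a(r\psi_z)=\cO(\rho^{1-\sigma}\jz^{-1}\vartheta)$, and Lemma \ref{transport}a) gives $\psi_z\in\cC$. Thus $\psi\in\cV$, and Proposition \ref{propL} is proved.

\section{The global solution and its scattering data}\label{s:glob}

In this section we prove parts a) and b) of Theorem \ref{main}, and we show that $S$ is smooth tame. The main step is the following.

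\begin{prop}\label{exist}
There is a smooth tame map $d\mapsto(v,p)$, from a neighborhood of $0$ in $\cD^\sigma$ to $\cV\times\cP$, such that $\cN=\Theta=0$ and $(v,p)|_{\tau=0}=d$. It sends $0$ to $0$.
\end{prop}

\subsection{The approximate inverse}
We apply Theorem \ref{NM}b) to
\[
\Psi(v,p;d)=\big(\cN,\ \Theta,\ (v,p)|_{\tau=0}-d\big)\in\cO(\rho^{-2-\sigma})\times\cC\times\cD^\sigma.
\]
Formulas \eqref{delta} and \eqref{tb} define $\delta$ and $\tb$ as linear functions of an arbitrary element $(\cN,\Theta)$ of $\cO(\rho^{-2-\sigma})\times\cC$. On $W_4$ we have $M\delta=-E'\Theta$, so the terms with $m$ in \eqref{tb} cancel there. Therefore
\begin{equation}\label{errsize}
\delta=\cO(\rho^{1-\sigma}\jz^{-1}),\qquad \tb=\cO(\rho^{-2-\sigma}\jz^{-1}\lambda^\eta).
\end{equation}
Given $(f_1,f_2,(\dot u_0,\dot u_1))$ in the target space of $\Psi$, we construct $(\dot v,\dot p)$ in three steps.

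First, let $\psi\in\cV$ solve
\[
L\psi=\tJ f_1-\tJ K(f_2/\tJ)+E(f_2/\tJ)_z,\qquad (\psi,\psi_z)|_{\tau=0}=(\dot u_0,\ \tau_z\dot u_1+f_2).
\]
The source lies in $\cF$ by \eqref{LW}, so Proposition \ref{propL}a) applies. With $\varpi_1=(\psi_z-f_2)/\tJ$, the equation says that
\[
(\Lambda+mE')\psi-K\varpi_1+E\,\partial_z\varpi_1/\tJ=f_1.
\]

Second, let $\dot\phi=\cO(\rho^{1-\sigma})$ solve \eqref{dotphi}, and put $\dot v=\psi+p\dot\phi$. Since $p\dot\phi=\cO(\rho^{-\sigma}\jz^{-\sigma})$, we have $\dot v\in\cV$.

Third, solve $K\varpi_2=\chi_3\tb\dot\phi$ in $W_3$ with zero boundary values, and extend $\varpi_2$ by zero. By \eqref{errsize}, $r^2\tb\dot\phi=\cO(\rho^{1-\sigma-2\eta}\jz^{-1})$. So Lemma \ref{transport}a) gives $\varpi_2=\cO(\rho^{-\sigma-2\eta}\jz^{-1})$. Put $\dot p=\varpi_1+\varpi_2+m\dot\phi$.

By \eqref{linsys}, this variation satisfies $(\dot v,\dot p)|_{\tau=0}=(\dot u_0,\dot u_1)$ and
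\begin{equation}\label{quad}
\dot\cN=f_1+(1-\chi_3)\tb\dot\phi,\qquad \dot\Theta=f_2-\tJ\varpi_2-\delta\dot p.
\end{equation}
We check that $\dot p\in\cP$. Outside $W_5$ its definition gives $\dot p=\cO(\rho^{-1-\sigma})$. On $W_4$ we have $\dot T=\dot\cN=f_1$, so by \eqref{var}
\[
K\dot p=\Lambda\psi+b\dot\phi-f_1=\cO(\rho^{-2-\sigma}).
\]
Lemma \ref{transport}c), applied to $r\dot p$, now gives $\dot p\in\cP$.

The error terms in \eqref{quad} are bilinear in $(\cN,\Theta)$ and $(f_1,f_2,\dot u_0,\dot u_1)$. They lie in the target space, since
\[
(1-\chi_3)\tb\dot\phi=\cO(\rho^{-2-2\sigma}),\quad
\tJ\varpi_2=\cO(\rho^{-\sigma-\eta}\jz^{-1}),\quad
\delta\dot p=\cO(\rho^{-\sigma}\jz^{-1-\sigma}).
\]
All the operations used are smooth tame. Theorem \ref{NM}b) proves Proposition \ref{exist}.

\subsection{The solution and its asymptotics}
Let $(v,p)$ be given by Proposition \ref{exist}. Since $\Theta=0$, we have $J=\tJ>0$. For each $x$, the increasing function $\phi(\cdot,x)$ agrees with $\tau(\cdot,x)$ outside $W_2$. So $(z,x)\mapsto(\phi,x)$ is a diffeomorphism from $X$ onto $[0,\infty)\times\R^3$. Define $u$ by $u(\phi,x)=v$, and let $q=-z$.

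By \eqref{chain}, $u$ solves \eqref{qwe} and \eqref{init}, and $q$ solves \eqref{eik} in the image of $W_3$. Uniqueness of smooth solutions is standard, by finite speed of propagation. The region $\Omega$ is the image of $W_4$. The bounds in Theorem \ref{main}a) follow from $v\in\cV$, $p\in\cP$ and $h=\cO(\rho^{1-\sigma})$.

Put $\Xi=\Xi_0+\frac12GP\log\jz$. This function lies in $\cS^{\sigma'}$ for every $\sigma'<\sigma$. On $W_4$ we have
\begin{equation}\label{asy}
rp=P+\cO(r^{-\sigma}),\qquad \log J=-\tfrac12GP\log r+\Xi+\cO(r^{-\sigma}\log r).
\end{equation}
Also $\mu=-(1+\phi_r)/J$ and $U_q=-rpJ$, with $\phi_r=1+\cO(r^{-\sigma})$. Theorem \ref{main}b) follows, with
\[
A(q,\omega)=-P(-q,\omega),\qquad A_1(q,\omega)=-2e^{-\Xi(-q,\omega)}.
\]

\subsection{The scattering map}
In terms of $z$, the operator $\cG$ evaluates its argument at the points $z=-q_l$.

\begin{lem}\label{lemG}
For $a\in\cS^\beta$ we have $\|\cG a\|_{C^k(\Sph)}\leq C\|a\|_{k'}$ whenever $k'\geq\max\{0,\,k+4-n\beta\}$.
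\end{lem}

\begin{proof}
Since $H^{k+2}(\Sph)\subset C^k(\Sph)$, the $l$th term has $C^k$ norm at most $C(1+l)^{k+2-k'}q_l^{-\beta}\|a\|_{k'}$. This is at most $C(1+l)^{-2}\|a\|_{k'}$.
\end{proof}

Put $H(z,\omega)=-F(-z,\omega)$ and $\wh P(z,\omega)=-\wh A(-z,\omega)$. Then \eqref{defF} and \eqref{norm} become
\begin{equation}\label{defH}
H_z=e^\Xi,\qquad \cG(H-z)=0,\qquad \wh P\circ H=P,
\end{equation}
where the composition is in the first variable. Explicitly, $H-z=(1-\cG)\int_0^z(e^\Xi-1)$. So $H-z\in\cS^{\sigma-\eta-1}$ is a smooth tame function of $d$ that vanishes at $0$. For small $d$, the map $H$ is a diffeomorphism close to the identity in the variable $\arcsinh z$. It follows that $S:d\mapsto\wh A\in\cS^\sigma$ is smooth tame, for every choice of $n$.

\section{Inversion of the scattering map}\label{s:inv}

By Theorem \ref{NM}a), part c) of Theorem \ref{main} is a consequence of the following proposition.

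\begin{prop}\label{propS}
If $n$ is large enough, then $DS(d):\cD^\sigma\to\cS^\sigma$ is bijective for all small $d$, with a tame inverse.
\end{prop}

In Section \ref{s:back} we construct linearized solutions with prescribed behavior at null infinity. In Section \ref{s:uniq} we classify those with zero radiation field. The integer $n$ enters only in Section \ref{s:origin}.

\subsection{Setup}
The background $(v,p)$ is now an exact solution. So $\tJ=J$, $MJ=0$ in $W_3$, and $v_z=pJ$. Lemma \ref{jac} gives, on $W_3$,
\begin{equation}\label{coef2}
J^{\pm1}-1=\cO(\jz^{-\sigma}\lambda^\eta),\qquad \partial_z\ell^i,\ \partial_zE'=\cO(\rho^{-1}\jz^{-\sigma}\lambda^\eta).
\end{equation}

A \emph{pair} $(w,\varphi)$ consists of a function $w$ on $X$ and a function $\varphi$ on $W_3$. It plays the role of $(\dot v,\dot\phi)$, except that $\varphi$ is subject to no boundary condition. To a pair we associate
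\begin{gather*}
\psi=w-\chi_3p\varphi,\qquad y=(\psi_z+p_z\varphi)/J,\qquad j=\varphi_z/J,\\
R_2=M\varphi+E'\psi,\qquad R_1=L\psi-\chi_3p_zR_2.
\end{gather*}
The pair is \emph{exact} if $R_1=R_2=0$, and then $L\psi=0$. It is \emph{normalized with data $B$} if, locally uniformly in $(z,\omega)$,
\[
ry\to B(z,\omega),\qquad j+\tfrac12GB\log r\to0\qquad\text{as }r\to\infty.
\]
We shall use the identities
\begin{align}
w_z&=J(y+pj),\qquad R_1=J(\Lambda\psi+b\varphi-Ky)&&\text{on }W_4,\label{id1}\\
\partial_zR_2&=J(2\ell j+E'y)+2(\partial_z\ell^i)\varphi_i+(\partial_zE')(\psi+p\varphi)&&\text{on }W_3.\label{id2}
\end{align}
The formula for $R_1$ is \eqref{alg} with $\dot p=y$ and $\dot\phi=\varphi$. To get \eqref{id2}, differentiate $R_2=2\ell\varphi+E'(\psi+p\varphi)$ and use $MJ=0$.

If $w=\cO(\rho^{-\beta})$ and $\varphi=\cO(\rho^{1-\beta})$, then \eqref{Bmap} and \eqref{coef} give
\begin{equation}\label{id3}
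R_1=\tau_z\Box w+\cO(\rho^{-2-\beta-\sigma})\ \text{ outside }W_5,\qquad
R_2=2\varphi_r+Gw+\cO(\rho^{-\beta-\sigma})\ \text{ on }W_3.
\end{equation}
Finally, given functions $y$ and $j$ on $W_3$, we can form the pair
\begin{equation}\label{lift}
w=\chi_3\int_0^zJ(y+pj),\qquad \varphi=\int_0^zJj.
\end{equation}
The functions associated with this pair are the given $j$ on $W_3$ and the given $y$ on $W_4$.

\subsection{Solving from infinity}\label{s:back}

\begin{lem}\label{back}
\begin{enumerate}[\rm a)]
\item For $B\in\cS^\sigma$ there is an exact pair, normalized with data $B$, such that $w=\cO(\rho^{-\sigma})$ and $\varphi=\cO(\rho^{1-\sigma+\eta})$.
\item For $f\in C^\infty(\Sph)$ there is an exact pair $(w_f,\varphi_f)$, normalized with data $0$, such that $w_f=\cO(\rho^{-1-\sigma})$ and $\varphi_f-f=\cO(\rho^{-\sigma})$. The $k$th norms of $w_f$ and $\varphi_f-f$ in these spaces are at most
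\begin{equation}\label{small}
C_k\big(\|d\|_{k_0}\|f\|_{C^{k+k_0}}+\|d\|_{k+k_0}\|f\|_{C^{k_0}}\big).
\end{equation}
\end{enumerate}
Both pairs are given by tame linear operators.
\end{lem}

\begin{proof}
We say that a pair has \emph{errors of type $(\beta,\gamma)$} if
\[
R_1=\cO(\rho^{-2-\beta}\lambda^\gamma),\qquad R_2=\cO(\rho^{-\beta}),\qquad \partial_zR_2=\cO(\rho^{-1-\beta}\lambda^\gamma).
\]
A \emph{correction of order $\beta$} is a pair, normalized with data $0$, with $w=\cO(\rho^{-\beta})$ and $\varphi=\cO(\rho^{1-\beta})$. We improve the errors by adding corrections. In Steps 1--3, $R_1$ and $R_2$ denote the errors to be removed, and primes denote quantities that belong to the correction.

\smallskip\noindent
\emph{Step 1. If $\gamma\geq0$, $\gamma+2\eta\leq\beta$ and $\gamma+3\eta\leq1$, a correction of order $\beta$ turns type $(\beta,\gamma)$ into type $(\beta,0)$.}

Solve from infinity, on $W_3$,
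\[
Ky'=R_1/J,\qquad 2\ell j'+E'y'=-\partial_zR_2/J.
\]
Then $ry',\,j'=\cO(\rho^{-\beta}\lambda^{\gamma+\eta})$. Define $(w',\varphi')$ by \eqref{lift}. By \eqref{intz},
\[
w',\ \psi',\ \varphi'/\rho=\cO(\rho^{-\beta}\lambda^{\gamma+2\eta-1}).
\]
By \eqref{id1} and \eqref{id2}, on $W_4$ the new values of $R_1$ and $\partial_zR_2$ are
\[
J(\Lambda\psi'+b\varphi')=\cO(\rho^{-2-\beta}),\qquad
2(\partial_z\ell^i)\varphi'_i+(\partial_zE')w'=\cO(\rho^{-1-\beta}).
\]
The remaining bounds follow from \eqref{id3}.

\smallskip\noindent
\emph{Step 2. If $\beta\geq\sigma$ and $\beta\neq1$, a correction of order $\beta$ turns type $(\beta,0)$ into type $(\beta+\sigma,\sigma+\eta)$.}

By Lemma \ref{flat}b), solve $\tau_z\Box w'=-R_1$ with $w'=\cO(\rho^{-\beta})$ and $w'_z=\cO(\rho^{-1-\beta})$. Next solve $2\varphi'_r=-R_2-Gw'$ as follows. On $\{z=0\}$, integrate from $r=3$ if $\beta<1$, and from $r=\infty$ if $\beta>1$. Obtain $\varphi'_z$ by integrating the differentiated equation from $r=\infty$. Then $\varphi'=\cO(\rho^{1-\beta})$ and $\varphi'_z=\cO(\rho^{-\beta})$. In particular $ry',\,j'=\cO(\rho^{-\beta}\lambda^\eta)$, so this pair is a correction.

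On $W_4$, formulas \eqref{id1}, \eqref{LW}, \eqref{coef} and \eqref{coef2} give
\begin{align*}
R_1'&=J(\Lambda\psi'+b\varphi')-(K+E'p)(w'_z-p\varphi'_z)=\Box w'+\cO(\rho^{-2-\beta}\jz^{-\sigma}\lambda^\eta),\\
R_2'&=2\varphi'_r+Gw'+\big[2(\ell-\partial_r)\varphi'+(E'-G)w'\big].
\end{align*}
The bracket is $\cO(\rho^{-\beta-\sigma})$, and its $z$-derivative is $\cO(\rho^{-1-\beta}\jz^{-\sigma}\lambda^\eta)$. Since $\jz^{-\sigma}=\rho^{-\sigma}\lambda^\sigma$, these are the required bounds. Outside $W_4$ we use \eqref{id3}.

\smallskip\noindent
\emph{Step 3. Errors of type $(\beta,0)$ with $\beta\geq N$ are removed by a correction of order $2$.}

Here $N$ is as in Proposition \ref{propL}b). Solve $L\psi'=-R_1-\chi_3p_zR_2$ with $\psi'=\cO(\rho^{-2})$. Then solve $M\varphi'=-R_2-E'\psi'$ from infinity, so that $\varphi'=\cO(\rho^{-1})$. Put $w'=\psi'+\chi_3p\varphi'$.

\smallskip
We alternate Steps 1 and 2, regarding type $(1,0)$ as type $(1-\eta,0)$ if it occurs. After finitely many rounds Step 3 applies. It remains to provide the starting pairs.

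For a), use \eqref{lift} with $y=B/r$ and $j=-\frac12GB\log r$. Since $j=\cO(\rho^\eta\jz^{-\sigma})$,
\[
w,\ \psi=\cO(\rho^{-1}\jz^{1-\sigma}\lambda^{2\eta}),\qquad \varphi=\cO(\rho^\eta\jz^{1-\sigma}\lambda^\eta).
\]
By \eqref{coef}, the leading terms cancel in $Ky$ and in $2\ell j+E'y$. This gives $Ky=\cO(\rho^{-2-\sigma})$ and $2\ell j+E'y=\cO(\rho^{-1-\sigma}\lambda^\eta)$. The function $y$ associated with the pair differs from $B/r$ only outside $W_4$, and there by $\cO(\rho^{-1-\sigma})$. So \eqref{id2} gives $\partial_zR_2=\cO(\rho^{-1-\sigma}\lambda^{2\eta})$. Since $R_2=0$ at $z=0$, we get $R_2=\cO(\rho^{-\sigma})$. Then \eqref{id1} on $W_4$, and the definition of $R_1$ elsewhere, show that the errors have type $(\sigma,2\eta)$.

For b), start with $w=0$ and $\varphi=f(\omega)$. Then $y=j=0$ on $W_4$, and $R_2=2\ell f+(1-\chi_3)E'pf$. By \eqref{coef}, \eqref{coef2} and \eqref{id1}, the errors have type $(1+\sigma,\sigma+\eta)$. They vanish when $d=0$, and they are smooth tame in $d$, so they obey bounds of the form \eqref{small}. All the corrections have order at least $1+\sigma$ and inherit such bounds.
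\end{proof}

\subsection{Uniqueness from infinity}\label{s:uniq}

\begin{lem}\label{uniq}
Let $(w,\varphi)$ be an exact pair, normalized with data $0$. If $w=\cO(\rho^{-\sigma+\eta})$ and $\varphi=\cO(\rho^{1-\sigma+\eta})$, then $(w,\varphi)=(w_f,\varphi_f)$ for some $f\in C^\infty(\Sph)$.
\end{lem}

\begin{proof}
Suppose that $w=\cO(\rho^{-\beta})$ and $\varphi=\cO(\rho^{1-\beta})$, where $\beta\geq\sigma/2$ and $\beta+\sigma\neq1$. We show that $\beta$ can be increased by $\sigma$.

Since $ry$ and $j$ tend to zero, Lemma \ref{transport}c) shows that they are the solutions from infinity of \eqref{id1} and \eqref{id2}. So on $W_4$
\[
y=\cO(\rho^{-1-\beta}),\qquad j=\cO(\rho^{-\beta}\lambda^{2\eta}),\qquad
w_z-y=(J-1)y+pJj=\cO(\rho^{-1-\beta}\jz^{-\sigma}\lambda^{3\eta}).
\]
Compare \eqref{box} with $\Lambda\psi+b\varphi-Ky=0$, and use \eqref{id3} outside $W_4$. This gives
\[
\Box w=\cO(\rho^{-2-\beta-\sigma}\lambda^{\sigma+3\eta}).
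\]
The uniqueness statement in Lemma \ref{flat}b) applies to $w$. Hence $w=\cO(\rho^{-\beta-\sigma})$, and both $w_z$ and $y$ are $\cO(\rho^{-1-\beta}\jz^{-\sigma}\lambda^{3\eta})$.

Returning to \eqref{id2}, we find $j=\cO(\rho^{-\beta}\jz^{-\sigma}\lambda^{3\eta})$. Therefore, on $W_4$,
\[
\varphi(z,x)-\varphi(0,x)=\int_0^zJj=\cO(\rho^{1-\beta-\sigma}).
\]
By \eqref{id3}, we also have $\varphi_r=\cO(\rho^{-\beta-\sigma})$ on $W_3$. Integrate this along $\{z=0\}$ and across $W_3\setminus W_4$. We obtain $\varphi=\cO(\rho^{1-\beta-\sigma})$ if $\beta+\sigma<1$. If $\beta+\sigma>1$, we obtain $\varphi=f(\omega)+\cO(\rho^{1-\beta-\sigma})$ for a smooth function $f$.

Iterate, decreasing $\beta$ slightly if necessary to avoid $\beta+\sigma=1$. When the exponent first exceeds $1$, subtract $(w_f,\varphi_f)$. The difference has $\varphi\to0$, so no further function of $\omega$ appears, and the iteration continues indefinitely. For the difference we therefore have $\psi=\cO(\rho^{-N})$, and $\psi=0$ by Proposition \ref{propL}b). Then $M\varphi=0$, and $\varphi=0$ by Lemma \ref{transport}b).
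\end{proof}

\subsection{The origin of retarded time}\label{s:origin}
Let $\dot d\in\cD^\sigma$, and let dots now denote derivatives of the solution map in the direction $\dot d$. By Lemma \ref{linear}, $\psi=\dot v-p\dot\phi$ is the unique solution of $L\psi=0$ with Cauchy data $\dot d$. This $\psi$ and $\varphi=\dot\phi$ define an exact pair, for which $y=\dot p$ and $j=\dot J/J$.

The other exact pairs with the same $\psi$ have
\[
\varphi=\dot\phi-J\varkappa,\qquad \ell\varkappa=0.
\]
We consider those with $\varphi=\cO(\rho^{1-\sigma+\eta})$. By Lemma \ref{transport}c), they correspond bijectively to the limits $\varkappa_\infty\in\cS^{\sigma-\eta-1}$ of $\varkappa$. For such a pair,
\[
y=\dot p-p_z\varkappa,\qquad j=\dot J/J-\varkappa_z-\varkappa\,\partial_z\log J.
\]
We differentiate \eqref{asy} with respect to $d$ and $z$, and use $H_z=e^\Xi$. As $r\to\infty$ we get
\[
ry\to B:=\dot P-P_z\varkappa_\infty,\qquad j+\tfrac12GB\log r\to\partial_z(\dot H-H_z\varkappa_\infty)/H_z.
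\]
So the pair is normalized exactly when $c:=\dot H-H_z\varkappa_\infty$ depends only on $\omega$. In that case \eqref{defH} gives $\cG\dot H=0$ and $\dot{\wh P}\circ H=\dot P-P_z\dot H/H_z$. That is,
\begin{equation}\label{key}
c=-\cG(H_z\varkappa_\infty),\qquad \dot{\wh P}\circ H=B-c\,P_z/H_z.
\end{equation}
The pairs of Lemma \ref{back} have Cauchy data in $\cD^\sigma$. So each of them has a well-defined $c\in C^\infty(\Sph)$, which depends linearly and tamely on $B$ or $f$.

\begin{lem}\label{origin}
If $n$ is large and $d$ is small, the map that sends $f$ to the function $c$ of the pair $(w_f,\varphi_f)$ is a bijection of $C^\infty(\Sph)$, with a tame inverse.
\end{lem}

\begin{proof}
For this pair $\psi=\cO(\rho^{-1}\jz^{-\sigma})$, so \eqref{dotphi} gives $\dot\phi=\cO(\jz^{-\sigma}\lambda^\eta)$. Since $\varkappa=(\dot\phi-\varphi_f)/J$, it follows that $(\varkappa+f)|_{\partial W_3}\in\cS^\sigma$. Also $r\ell(\varkappa+f)=r\ell f=\cO(\rho^{-\sigma})$. Hence $\varkappa_\infty+f\in\cS^\sigma$, by Lemma \ref{transport}c). Thus
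\[
c=f+\cG\Sigma f,\qquad \Sigma f:=-e^\Xi\varkappa_\infty-f\in\cS^{\sigma-\eta}.
\]
Each quantity estimated here obeys a bound of the form \eqref{small}, and so does $\Sigma f$. The operator $\Sigma$ does not involve $n$, and therefore neither does the integer $k_0$ in that bound.

Choose $n$ with $n(\sigma-\eta)\geq k_0+5$. For $k\geq k_0+1$, Lemma \ref{lemG} with $k'=k-k_0-1$ gives
\[
\|\cG\Sigma f\|_{C^k}\leq C_k\big(\|d\|_{k_0}\|f\|_{C^{k-1}}+\|d\|_{k-1}\|f\|_{C^{k_0}}\big).
\]
By density this extends to all $f\in C^{k-1}$. For small $d$, the operator $1+\cG\Sigma$ is thus invertible on $C^{k_0+1}$ by a Neumann series. The relation $f=c-\cG\Sigma f$ and induction on $k$ show that $f$ is smooth when $c$ is, and they give the tame estimate.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propS}]
Given $\dot{\wh P}\in\cS^\sigma$, take the pair of Lemma \ref{back}a) with $B=\dot{\wh P}\circ H$. By Lemma \ref{origin}, we can add a pair $(w_f,\varphi_f)$ so that the sum has $c=0$. By \eqref{key}, the Cauchy data $\dot d$ of the sum are a preimage of $\dot{\wh P}$. Each step is tame.

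Conversely, suppose that $\dot d$ gives $\dot{\wh P}=0$. Take the pair with $\varkappa_\infty=\dot H/H_z$. It is normalized and has $c=0$, so $B=0$ by \eqref{key}. By Lemma \ref{uniq}, it equals $(w_f,\varphi_f)$ for some $f$. By Lemma \ref{origin}, $f=0$. Hence $\psi=0$ and $\dot d=0$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Approximation and sharpness}\label{s:app}

\subsection{Compactly supported data}
We prove Corollary \ref{cor}. By finite speed of propagation, $u=0$ for $t\leq r-R$. Fix $z\leq-R$. With $v=u(\tau+h,x)$, equation \eqref{gauge} is a first order equation for $h(z,\cdot)$, and $h=0$ also solves it. The difference of two solutions satisfies a homogeneous linear transport equation with zero boundary values, so $h(z,\cdot)=0$.

Consequently $v=p=0$, $J=1$ and $P=\Xi=0$ for $z\leq-R$. There $H-z$ depends only on $\omega$, and it vanishes because $\cG(H-z)=0$. So $\wh A=0$ for $q\geq R$. The smoothness of $\wh A$, and the fact that it determines $d$, are contained in Theorem \ref{main}c).

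For $z\leq-R$ we have $u=\wh u=0$. It therefore suffices to estimate $u-\wh u$ at points of $W_4$ with $z\geq-R$ and $r$ large. At such a point,
\[
t-r+R=\int_{-R}^zJ\,dz',\qquad ru=\int_{-R}^zrpJ\,dz'.
\]
By \eqref{asy}, $J=H_zr^{-GP/2}(1+O(r^{-\sigma}\log r))$ and $rp=P+O(r^{-\sigma})$. Substitute these, and change variables to $q'=-H(z',\omega)$. Let $t'$ be the time at which $\wh q(t',x)=-H(z,\omega)$. We obtain
\[
|t-t'|+|ru(t,x)-r\wh u(t',x)|\leq C(t-r+R)\,r^{-\sigma}\log r.
\]
Since $|\partial_t(r\wh u)|=|\wh A(\wh q,\omega)|\leq C$, the corollary follows.

\subsection{The range of $\sigma$}\label{s:sharp}
For a smooth even function $a$ on $\R$, consider the free radial wave
\[
u_a(t,x)=\frac1r\int_{-r-t}^{r-t}a(s)\,ds.
\]
Its data are $u_0=r^{-1}\int_{-r}^ra$ and $u_1=0$, and $r\partial_tu_a=-a(r-t)+a(r+t)$.

Let $\sigma=0$, let $g$ be the Minkowski metric, and take $a(s)=\varepsilon\sin\log\lra{s}$. The data tend to $0$ in $\cD^0$ as $\varepsilon\to0$. But $r\partial_tu_a$ has no limit along any outgoing null ray. So no scattering data exist, and part b) of Theorem \ref{main} fails.

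Now let $\sigma\geq1$ and let $g$ be arbitrary. The map $S$ is defined on small data in $\cD^\sigma\subset\cD^{1/2}$. Its derivative at $0$ sends the data of a free wave to $-\lim r\partial_tu$, and it is injective on $\cD^{1/2}$ by Proposition \ref{propS}. The only preimage of $a=\lra{q}^{-\sigma}\in\cS^\sigma$ is therefore given by the data of $u_a$. For these data $r^\sigma u_0=r^{\sigma-1}\int_{-r}^ra$ is unbounded, so they do not belong to $\cD^\sigma$. Hence $S$ is not a local diffeomorphism from $\cD^\sigma$ to $\cS^\sigma$, and part c) fails.

\end{document}
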